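# Steady Boltzmann flow past a convex body at arbitrary Mach number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonnegative steady solutions of the hard-sphere Boltzmann equation outside a reflecting convex body in $\mathbb R^3$, for every nonzero velocity at infinity: subsonic, sonic or supersonic. The body must be thin compared with the mean free path, but it may have any prescribed length and wall temperature. The flow is asymptotically stable and is the large-time limit of an impulsive start. We justify the free-molecular drag with an error bound. In the supersonic case we prove that the disturbance is exponentially small away from the Mach cone.

## 1. The problem and the results

Let $O\subset\mathbb R^3$ be compact and convex with nonempty interior. Put $\Omega=\mathbb R^3\setminus O$, and let $n$ be the unit normal pointing into $\Omega$, which exists a.e. on $\partial O$. Write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $D=\partial_t+v\cdot\nabla_x$. We study
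$$
DF=Q(F,F)\ \text{ in }\Omega\times\mathbb R^3,\qquad F=\mathcal RF\ \text{ on }\Sigma_+,\qquad F\to M\ \text{ as }|x|\to\infty, \tag{1}
$$
where $\Sigma_\pm=\{(x,v):x\in\partial O,\ \pm v\cdot n>0\}$ and
$$M(v)=(2\pi)^{-3/2}e^{-|v-U|^2/2}.$$
The sound speed is $c=\sqrt{5/3}$, and the mean free path is of order one. The collision operator is $Q(f,g)=Q^+(f,g)-f\,\nu[g]$, with
$$
Q^+(f,g)=\iint_{\mathbb R^3\times S^2}|(v-v_*)\cdot\omega|\,f(v')g(v_*')\,dv_*d\omega,\qquad \nu[g]=2\pi\int|v-v_*|g(v_*)\,dv_*,
$$
$v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$.

The boundary condition is Maxwell's law $\mathcal R=\mathcal R_s+\mathcal R_d$:
$$
\mathcal R_sF=(1-\alpha)F(x,v-2(v\cdot n)n),\qquad
\mathcal R_dF=\alpha\,\frac{e^{-|v|^2/2T_w}}{2\pi T_w^2}\int_{u\cdot n<0}F(x,u)|u\cdot n|\,du .
$$
The functions $\alpha(x)\in[0,1]$ and $T_w(x)\in[T_*^{-1},T_*]$ are only assumed measurable.

Solutions are mild: they are absolutely continuous, and satisfy the equation, along almost every characteristic. Traces are limits along characteristics. Pointwise bounds are meant almost everywhere.

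### Previous results

Ukai and Asano [1, 2] proved existence and stability of the steady flow past a convex body **when $|U|$ is small**. Ukai, Yang and Zhao [3] and Xia [4] developed this near-equilibrium theory further, allowing small temperature differences. Maslova [5] treated the exterior problem with prescribed inflow by linearization at the Maxwellian at infinity; see the account in [6].

Esposito, Guo and Marra [6] constructed the flow past a diffusely reflecting body when the Mach and Knudsen numbers are both small. Guo and Jung [7] treated the corresponding time-dependent limit. Supersonic rarefied flows have been computed numerically, for example in [8].

To my knowledge, no existence theorem for the steady problem (1) was known without smallness of $U$. In particular, none was known for supersonic flow. The obstruction is that $\mathcal RM-M$ is then of order one, so the solution is not a small perturbation of $M$.

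### New results

Fix $L\ge1$. We assume one of the following, with $0<\varepsilon\le1$.

* **(A) Small body** (Knudsen number of order $1/\varepsilon$): $O\subset\{|x|\le\varepsilon\}$. Put $\delta=\varepsilon$.
* **(B) Slender body:** $O\subset\{|x|\le L,\ |x\times e|\le\varepsilon\}$ for some unit vector $e$. Put $\delta=\sqrt\varepsilon$.

In (B), both $L$ and the angle between $e$ and $U$ are arbitrary.

For $x\in\Omega$, let $\Gamma_x=\{v:x-sv\in O\text{ for some }s>0\}$. For $v\in\Gamma_x$, let $t_b$ be the first such $s$, and put $x_b=x-t_bv$. On $\partial O$, put $\Gamma_x=\{v\cdot n>0\}$ and $t_b=0$. The free-molecular flow is
$$
F_{\rm fm}=M+1_{\Gamma_x}(v)\,\varphi_0(x_b,v),\qquad \varphi_0=\mathcal RM-M .
$$

**Theorem 1 (steady flow).** Let $U\ne0$ and $L,T_*\ge1$ be arbitrary. There are $k\ge8$ and $\delta_0,\kappa,C>0$, depending only on $U,L,T_*$, such that for $\delta\le\delta_0$ problem (1) has a steady solution $F_s\ge0$ with the following properties.

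1. *Decay:*
$$|F_s-M|\le C\langle v\rangle^{-k}\big(e^{-\kappa|x|}+\delta\langle x\rangle^{-1}\big).$$
2. *Free-molecular approximation:* in $\Omega$ and on $\partial O$,
$$\int\langle v\rangle^3|F_s-F_{\rm fm}|\,dv\le C\delta .$$
In particular, the force on the body and the heat transfer differ from their free-molecular values by at most $C\delta|\partial O|$.
3. *Mach cone:* if $|U|>c$, let $\mathcal C=\bigcup_{t\ge0}\overline B(Ut,ct)$. For some $\kappa'=\kappa'(U)>0$,
$$
|F_s-M|\le C\langle v\rangle^{-k}\Big(e^{-\kappa|x|}+\frac{\delta}{\langle x\rangle}\,e^{-\kappa'\operatorname{dist}(x,\mathcal C)^2/\langle x\rangle}\Big).
$$

Put $|f|_i=\sup_v\langle v-U\rangle^iM^{-1/2}|f(v)|$ and $\|p\|=\sup_x\langle x\rangle^2|p(x)|_{j+1}$. The exponent $j$ is fixed in Section 2.

**Theorem 2 (stability and impulsive start).** Let $0<\gamma<1$, and allow $\delta_0,C$ to depend also on $\gamma$. Suppose $\delta,\|p\|\le\delta_0$. Consider either

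* $F_0=F_s+p$, with $\mathcal E=\|p\|$, or
* $F_0=M+p$, with $\mathcal E=1$.

Then (1) has a global solution with $F(0)=F_0$, and
$$|F(t)-F_s|\le C\mathcal E(1+t)^{-\gamma}\langle v\rangle^{-k}.$$
It is unique among solutions for which $\langle v\rangle^kF$ is bounded on bounded time intervals. It is nonnegative if $F_0\ge0$.

In particular, $F_s$ is the only steady solution of the form $F_s+p$ with $\|p\|\le\delta_0$. We make no claim about bodies that are thick on the scale of the mean free path.

### Method

The starting point is the method of Li and Zhong [9] for the relativistic Cauchy problem, which follows Liu and Yu [10, 11]. One extracts the singular kinetic waves by Picard iteration and bounds the rest pointwise by diffusion and Huygens waves. The nonlinear estimate closes because the collision term is microscopic.

Here the singular wave is the beam of molecules leaving the body. It has amplitude of order one, but away from the body it occupies a small solid angle. The fluid waves are integrated over all past times in the frame of the body, and the envelope of the Huygens waves is the Mach cone.

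We also separate polynomial from Gaussian velocity tails, an idea of Caflisch [12] and of [13], in the form used in [14]. The class $O(|x|^{-1})$ and the starting problem come from Finn's work on the Navier–Stokes equations [15].

Constants below never depend on $O,\varepsilon,\alpha$ or $T_w$, except through $L$ and $T_*$.

## 2. The far field

For hard spheres $Q^+$ is symmetric. Put $\nu=\nu[M]$ and $\mathcal Kf=2Q^+(M,f)-M\nu[f]$. Let $G^\tau$ be the solution operator of $Df=(\mathcal K-\nu)f$ in the whole space.

Call $f$ *microscopic* if $\int(1,v,|v|^2)f\,dv=0$. The term $Q(f,f)$ is microscopic. We use Grad's classical estimates, valid for all large $i$:
$$
|\mathcal Kf|_i\le C|f|_i,\qquad |Q(f,g)|_i\le C|f|_{i+1}|g|_{i+1}. \tag{2}
$$
Throughout this section $\lambda=1+\tau$. The one deep result that we quote is the following.

**Theorem LY** (Liu–Yu [10, 11]; for this form see [14, Section 2]). *For every sufficiently large $i$ there are $C,D_0\ge1$ such that, if $f$ is supported in $|x|\le1$, then*
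$$|G^\tau f(x)|_i\le C\,\mathcal G(\tau,x-U\tau)\sup_y|f(y)|_i,$$
*where*
$$
\mathcal G(\tau,z)=\lambda^{-2}e^{-\frac{(|z|-c\tau)^2}{D_0\lambda}}+\lambda^{-3/2}e^{-\frac{|z|^2}{D_0\lambda}}+\frac{1_{|z|\le c\tau}}{(\lambda+|z|^2)^{3/2}}+e^{-\frac{\tau+|z|}{D_0}}.
$$
*If $f$ is microscopic, the bound holds with an additional factor $\lambda^{-1/2}$.*

The references take $U=0$; the general case is a Galilean transform. Fix $j$ so that (2) and Theorem LY hold for $i=j$ and $i=j+1$, with a common $D_0$.

Since $M$ is bounded below on the unit ball, there is $\nu_*=\nu_*(U)>0$ such that
$$
\nu[M1_{\{u\cdot\omega\le0\}}](v)\ge2\nu_*\langle v\rangle\qquad\text{for all }\omega\in S^2 . \tag{3}
$$
Define
$$\kappa=\min\Big(\frac{\nu_*}6,\frac1{2D_0}\Big),\qquad E(x)=e^{-2\kappa|x|},$$
$$
\mathcal H=\{\eta:|\eta|\le\kappa,\ U\cdot\eta+c|\eta|+D_0|\eta|^2\le0\},\qquad Z(x)=\min_{\eta\in\mathcal H}e^{-\eta\cdot x}.
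$$
Then $e^{-\kappa|x|}\le Z\le1$ and $Z(x)Z(y)\le Z(x+y)$. Finally, put
$$
\Phi(\tau,z)=\underbrace{\lambda^{-2}\Big(1+\frac{||z|-c\tau|}{\sqrt\lambda}\Big)^{-8}}_{\Phi^H}+\underbrace{(\sqrt\lambda+|z|)^{-3}\Big(1+\frac{|z|}\lambda\Big)^{-8}}_{\Phi^R},
$$
$$P_a(\tau,x)=\lambda^{-1/2}\big(\Phi(\tau,\cdot)*\langle\cdot\rangle^{-a}\big)(x-U\tau),\qquad 1<a\le2 .$$

**Lemma 1.** Let $Y=1$ or $Y=Z$, and let $i\in\{j,j+1\}$.

* If $|f(y)|_i\le Y(y)\langle y\rangle^{-a}$, then $|G^\tau f|_i\le C\sqrt\lambda\,YP_a$. If $f$ is also microscopic, then $|G^\tau f|_i\le CYP_a$.
* If $|f(y)|_i\le E(y)$, then $|G^\tau f|_i\le CZP_2$.

*Proof.* For $\eta\in\mathcal H$,
$$
\eta\cdot(z+U\tau)\le|\eta|(|z|-c\tau)-D_0|\eta|^2\tau\le\min\Big(\frac{|z|}{2D_0},\ \frac{(|z|-c\tau)_+^2}{4D_0\lambda}+D_0\kappa^2\Big).
$$
Use the first bound for the last term of $\mathcal G$, and the second for the other three terms. This gives $\mathcal G(\tau,z)\le CZ(z+U\tau)\Phi(\tau,z)$. Moreover,
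$$\Phi(\tau,z-y)\le C(1+|y|/\sqrt\lambda)^{11}\Phi(\tau,z).\tag{4}$$
Cut $f$ into pieces supported on unit cubes, which preserves the microscopic property. Apply Theorem LY to each piece and sum, using (4) and $Z(x-y)Z(y)\le Z(x)$. This proves the first assertion.

For the second, $E\le Ze^{-\kappa|\cdot|}$, so the same argument gives the bound $CZ(x)\,(\Phi*e^{-\kappa|\cdot|})(x-U\tau)$. By (4) and $\int_{|y|\le\sqrt\lambda}\langle y\rangle^{-2}dy\gtrsim\sqrt\lambda$,
$$\Phi*e^{-\kappa|\cdot|}\lesssim\Phi\lesssim\lambda^{-1/2}\,\Phi*\langle\cdot\rangle^{-2}.\qquad\square$$

The next lemma holds for every $U\neq0$, including $|U|=c$.

**Lemma 2.** For $0<\sigma<1$ and $T\ge0$,
$$
\int_T^\infty P_{1+\sigma}\,d\tau\le\frac{C_\sigma}{(1+T+|x|)^{\sigma}},\qquad
\int_0^\infty P_2\,d\tau\le\frac C{\langle x\rangle},\qquad
\sqrt\lambda\,P_2\le\frac C{1+\tau+|x|}.
$$

*Proof.* Put $w=x-U\tau$ and $X=1+\tau+|x|$, so that $\lambda+|w|\approx X$. Split $P_a=P_a^H+P_a^R$ according to $\Phi=\Phi^H+\Phi^R$.

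*The Huygens part.* For $0<a<2$, the mean of $|y|^{-a}$ over the sphere $|y-w|=\varrho$ is
$$\frac1{2\varrho|w|}\int_{|\varrho-|w||}^{\varrho+|w|}s^{1-a}ds\lesssim(\varrho+|w|)^{-a}.$$
So the mean of $\langle y\rangle^{-a}$ is $\lesssim(1+\varrho+|w|)^{-a}$. Since $|y|\ge|\varrho-|w||$ on this sphere, the mean of $\langle y\rangle^{-2}$ is
$$\lesssim|\varrho-|w||^{-1/4}(1+\varrho+|w|)^{-7/4}.$$

Put $\xi=(\varrho-c\tau)/\sqrt\lambda$. Then $\varrho\lesssim\lambda\langle\xi\rangle$. Considering $\varrho\ge c\tau/2$ and $\varrho<c\tau/2$ separately gives $X\lesssim\langle\xi\rangle^2(1+\varrho+|w|)$. Polar coordinates now give $P_a^H\lesssim X^{-a}$ for $a<2$, and
$$
P_2^H\lesssim X^{-7/4}\int_{\mathbb R}\frac{\langle\xi\rangle^{-2}\,d\xi}{|\sqrt\lambda\,\xi+c\tau-|w||^{1/4}}\lesssim X^{-7/4}\big(1+||w|-c\tau|\big)^{-1/4}.
$$
For $P^H$ this proves the first and third bounds, and the second when $|x|\le1$.

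For $|x|\ge1$, put $\tau=|x|s$ and $q(s)=\big|x/|x|-sU\big|^2-c^2s^2$. Then $||w|-c\tau|\gtrsim|x||q(s)|/(1+s)$, so
$$\int_0^\infty P_2^H\,d\tau\lesssim|x|^{-1}\int_0^\infty(1+s)^{-3/2}|q(s)|^{-1/4}ds.$$
Since $q(0)=1$, we can write $q=(1-z_1s)(1-z_2s)$ with $z_1,z_2\in\mathbb C$. By Cauchy–Schwarz, it suffices to bound $\int_0^\infty(1+s)^{-3/2}|1-zs|^{-1/2}ds$ uniformly in $z$. Replacing $z$ by its real part only increases this integral.

The set where $|1-zs|\ge\frac12$ contributes $O(1)$. Its complement is empty if $z\le0$, and otherwise contributes $O(z^{-1}(1+z^{-1})^{-3/2})=O(1)$.

*The remaining part.* Put $\Lambda=\sqrt\lambda+|w|$. If $|w|\le\sqrt\lambda$ or $|z|\ge|w|/2$, then $\Phi^R\lesssim(\Lambda+|z|)^{-3}$, and
$$\int(\Lambda+|z|)^{-3}|w-z|^{-a}dz\lesssim\Lambda^{-a}.$$
Otherwise $\langle w-z\rangle\gtrsim\Lambda$, and we integrate $\Phi^R$ over $|z|\le|w|/2$. Hence
$$
P_a^R\lesssim\lambda^{-1/2}\Lambda^{-a}\log\Big(2+\frac{\min(|w|,\lambda)}{\sqrt\lambda}\Big).\tag{5}
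$$
Considering $|w|\le\lambda$ and $|w|>\lambda$ separately gives $\sqrt\lambda P_2^R\lesssim X^{-1}$.

Now let $a=1+\sigma$ with $0<\sigma\le1$, and put $I=\{\tau:|x|/2\le|U|\tau\le2|x|\}$. Outside $I$ we have $\Lambda\gtrsim X$. So $P_a^R\lesssim X^{-a}$ there, which has the required integral.

On $I$ we have $\lambda\approx\langle x\rangle$ and $|w|\ge|U||\tau-\tau_0|$, where $\tau_0=x\cdot U/|U|^2$. By (5),
$$
\int_IP_a^R\,d\tau\lesssim\langle x\rangle^{-(1+a)/2}\int_{\mathbb R}\Big(1+\frac{|\tau-\tau_0|}{\langle x\rangle^{1/2}}\Big)^{-1-\sigma/2}d\tau\lesssim\langle x\rangle^{-(1+\sigma)/2}\le\langle x\rangle^{-\sigma}.
$$
This suffices, because $I$ meets $[T,\infty)$ only if $T\lesssim|x|$. $\square$

We shall work on the whole time axis. A pair $(W,\sigma)$ is *admissible* if either $W=1$ and $\sigma=1$, or
$$
W(t)=\big(1+\kappa\min(t_+,t_0)\big)^{-\gamma},\qquad\sigma=\frac{1-\gamma}2,\qquad 0<t_0<\infty.\tag{6}
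$$
In both cases $W(t-s)\le e^{\kappa s}W(t)$ for $s\ge0$. No constant will depend on $t_0$. Put
$$\mathbf GH(t)=\int_0^\infty G^\tau H(t-\tau)\,d\tau .$$

**Proposition 3.** Let $H=H_1+H_2$ with $H_2$ microscopic, and let $Y=1$ or $Y=Z$.

(a) If $|H_1|_j\le A_0E$ and $|H_2|_j\le A_0Y\langle x\rangle^{-2}$, then $g=\mathbf GH$ solves $Dg=(\mathcal K-\nu)g+H$, and
$$|g|_{j+1}\le CA_0Y\langle x\rangle^{-1}.$$

(b) Suppose in addition that $|H_1|_j\le A_1WE$ and $|H_2|_j\le A_1W\langle x\rangle^{-1-\sigma}$, with $(W,\sigma)$ as in (6). Then
$$|g|_{j+1}\le C_\gamma(A_0+A_1)W\langle x\rangle^{-\sigma}.$$

(c) For $t\ge0$, $\ |G^tp|_{j+1}\le C\|p\|(1+t+|x|)^{-1}$.

*Proof.* Lemmas 1 and 2 give (c). They also give the bound in (a) with $|g|_j$ in place of $|g|_{j+1}$.

For (b) with $|g|_j$, split the integral at $\tau=t_+/2$. On the first part $W(t-\tau)\le2W(t)$, so this part is bounded by
$$CA_1W\int_0^\infty P_{1+\sigma}\,d\tau\lesssim A_1W\langle x\rangle^{-\sigma}.$$
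Since $\sigma+\gamma<1$, the second part is bounded by
$$CA_0\int_{t_+/2}^\infty P_{1+\sigma+\gamma}\,d\tau\lesssim A_0(1+t_++|x|)^{-\sigma-\gamma}\lesssim A_0W\langle x\rangle^{-\sigma}.$$

Duhamel's formula for $G^\tau$ and Fubini's theorem give
$$g(t,x,v)=\int_0^\infty e^{-\nu s}(\mathcal Kg+H)(t-s,x-sv,v)\,ds,$$
so $g$ is a mild solution. Along this characteristic the weight $WY\langle x\rangle^{-\sigma}$ grows by at most $Ce^{\nu_*\langle v\rangle s/2}$, while $\nu\ge2\nu_*\langle v\rangle$. The integral therefore gains a factor $\langle v\rangle^{-1}$. Together with (2), this upgrades $|g|_j$ to $|g|_{j+1}$. $\square$

## 3. The near field

Put $m_\ell=\langle v\rangle^{-\ell}$ and $\overline M=e^{-|v|^2/(8T_*)}$. The functions $M$, $\sqrt M$, $|\varphi_0|$ and the wall Maxwellian are all bounded by $C\overline M$.

For a.e. $v\in\Gamma_x$, the backward ray hits $\partial O$ transversally at a point where $n$ exists. Let $v^\sharp$ be the specular reflection of $v$ at that point. The backward *broken characteristic* $(X(s),V(s))$ has velocity $v$ until $s=t_b$ and velocity $v^\sharp$ afterwards. By convexity it does not meet $O$ again. For $v\notin\Gamma_x$ it is straight.

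Put $\theta(x)=|\Gamma_x\cap S^2|^{3/5}$. Elementary geometry gives
$$
|\Gamma_x\cap S^2|\lesssim\frac{\varepsilon^2}{(\varepsilon+|x|)^2}\ \text{ in case (A)},\qquad
|\Gamma_x\cap S^2|\lesssim\frac{\varepsilon}{\varepsilon+|x\times e|}\ \text{ in case (B)}.\tag{7}
$$
In case (B), the same bound holds for the range of the azimuth of $v\in\Gamma_x$ about $e$.

Slow molecules, and molecules moving along a slender body, stay near the body long enough to collide. We account for them by a weight $\varpi\ge1$. For a unit vector $e'$, write $\varpi_{e'}(v)=(\langle v\rangle/|v\times e'|)^{1/2}$. Set
$$
\varpi(x,v)=\frac{\langle v\rangle}{|v|}\ \text{ in case (A)},\qquad
\varpi(x,v)=\varpi_e(v)+1_{\Gamma_x}(v)\varpi_e(v^\sharp)\ \text{ in case (B)}.
$$
This weight does not increase along backward broken characteristics.

Given a damping $\beta(t,x,v)\ge\nu_*\langle v\rangle$, let $r=\mathcal T_\beta S$ be the solution of
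$$Dr+\beta r=S,\qquad r=\mathcal R_sr\ \text{ on }\Sigma_+,$$
defined by integrating $e^{-\int_0^s\beta}S$ along the backward broken characteristic. After the reflection the integrand carries the factor $1-\alpha(x_b)$.

**Lemma 4.** Let $W$ be admissible. If $|S|\le WE\langle v\rangle m_\ell\,(A_0+A_1\varpi+A_2\theta)$, then
$$|\mathcal T_\beta S|\le WEm_\ell\Big(\frac2{\nu_*}(A_0+A_1\varpi)+C\delta A_2\varpi\Big).$$

*Proof.* We have $|V(s)|=|v|$ and $W(t-s)E(X(s))\le W(t)E(x)e^{\nu_*\langle v\rangle s/2}$. This handles $A_0$ and $A_1$. It remains to show that
$$\int_0^\infty\langle v\rangle e^{-\nu_*\langle v\rangle s/2}\theta(X(s))\,ds\le C\delta\varpi(x,v).$$

In case (A), $\theta\lesssim(1+|x|/\varepsilon)^{-6/5}$. Its integral with respect to arc length over any line is $O(\varepsilon)$, which gives the claim.

In case (B), $\theta\lesssim(\varepsilon/|x\times e|)^{1/2}$. On each of the at most two segments, $|X(s)\times e|\ge|V\times e||s-s_0|$ for some $s_0$. That segment therefore contributes at most $C\sqrt\varepsilon\,\varpi_e(V)$. $\square$

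The next lemma uses the fact that a convex mirror does not focus.

**Lemma 5.** In case (B), for each $x\in\Omega$ there are unit vectors $e_\pm$ such that
$$\varpi(x,\cdot)\le\varpi_e+2\varpi_{e_+}+2\varpi_{e_-}.$$

*Proof.* Take unit vectors $v_1,v_2\in\Gamma_x$ whose reflections are defined. Let $y_i=x-t_iv_i$ be their hitting points, $n_i$ the normals there, and $\lambda_i=v_i\cdot n_i>0$.

Convexity gives $n_1\cdot(y_2-y_1)\le0$, that is, $n_1\cdot v_2\ge\lambda_1t_1/t_2$. Likewise $n_2\cdot v_1\ge\lambda_2t_2/t_1$. Hence
$$
v_1^\sharp\cdot v_2^\sharp-v_1\cdot v_2\le-2\frac{t_1}{t_2}\lambda_1^2-2\frac{t_2}{t_1}\lambda_2^2+4\lambda_1\lambda_2\le0,
$$
and so $|v_1-v_2|\le|v_1^\sharp-v_2^\sharp|$.

Let $e_\pm$ be a limit point of a sequence of such unit vectors minimizing $|v^\sharp\mp e|$. The triangle inequality gives $|v-e_\pm|\le2|v^\sharp\mp e|$ for every such unit vector $v$.

For one choice of sign, $|v^\sharp\mp e|\le\sqrt2|v^\sharp\times e|$. For that sign, $|v\times e_\pm|\le2\sqrt2|v^\sharp\times e|$. This inequality is homogeneous in $v$, and the claim follows. $\square$

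**Lemma 6.** For $\ell\ge4$ we have $\int\varpi m_\ell\,dv\le C$. For $\ell\ge5$, uniformly in $x$:

(a) $Q^+(\varpi m_\ell,\varpi m_\ell)\le C_\ell\langle v\rangle m_\ell$ and $\nu[\varpi m_\ell]\le C\langle v\rangle$.

(b) $Q^+(\overline M1_{\Gamma_x},\varpi m_\ell)\le C_\ell\,\theta\langle v\rangle m_\ell$ and $\nu[\overline M1_{\Gamma_x}]\le C\theta\langle v\rangle$.

(c) Given $\iota>0$, for every sufficiently large $\ell$ there is $R$ such that $Q^+(\overline M,\varpi m_\ell)\le\iota\langle v\rangle m_\ell$ for $|v|>R$.

*Proof.* Let $\Pi$ be a plane at distance $d$ from the origin. We first show that
$$
\int_\Pi\varpi m_\ell\le c_\ell\langle d\rangle^{2-\ell}\ \text{ with }\lim_{\ell\to\infty}c_\ell=0,\qquad
\int_{\Pi\cap\{|u|\ge s\}}\varpi m_\ell\le C_\ell\langle s\rangle^{2-\ell}.\tag{8}
$$
By Lemma 5, it suffices to treat the weights $\langle u\rangle/|u|$ and $\varpi_{e'}(u)$.

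Use orthonormal coordinates $y\in\mathbb R^2$ on $\Pi$, centred at the point nearest the origin, with the first axis orthogonal to $e'$. Then
$$\langle u\rangle^2=\langle d\rangle^2+|y|^2,\qquad |u|\ge|y|,\qquad |u\times e'|\ge|y_1|.$$
Scaling $y$ by $\langle d\rangle$ gives the first bound, with
$$c_\ell=C\int_{\mathbb R^2}\big(|y|^{-1}\langle y\rangle^{1-\ell}+|y_1|^{-1/2}\langle y\rangle^{1/2-\ell}\big)dy .$$
This tends to zero by dominated convergence. The second bound follows in the same way from $\langle u\rangle^2\ge\frac12(\langle s\rangle^2+|y|^2)$.

Integrating (8) over parallel planes gives $\int\varpi m_\ell\le C$, and hence the bound on $\nu[\varpi m_\ell]$. The bound on $\nu[\overline M1_{\Gamma_x}]$ is immediate in polar coordinates.

For the gain terms we use Carleman's representation
$$Q^+(f,g)(v)=2\int\frac{f(v')}{|v-v'|}\Big(\int_{\Pi_{v,v'}}g\Big)\,dv',$$
where $\Pi_{v,v'}$ is the plane through $v$ orthogonal to $v-v'$. Its distance from the origin satisfies $d\ge|v|-2|v'|$.

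(a) Let $f=\varpi m_\ell$. Averaging over the planes through $v$ gives
$$
\int\frac{f(v')}{|v-v'|}dv'=\frac1{2\pi}\int_{S^2}\Big(\int_{v+\omega^\perp}f\Big)d\omega\lesssim\int_{S^2}\langle v\cdot\omega\rangle^{2-\ell}d\omega\lesssim\langle v\rangle^{-1}.
$$
One of $|v'|,|v_*'|$ is at least $|v|/\sqrt2$. By symmetry,
$$Q^+(f,f)(v)\le2Q^+(f,f1_{|\cdot|\ge|v|/\sqrt2})(v).$$
Now apply the second bound in (8).

(b) We have $\langle v\rangle\lesssim\langle d\rangle\langle v'\rangle$ and $\langle v\rangle/|v-v'|\le\langle v'\rangle(1+|v-v'|^{-1})$. So (8) gives
$$
Q^+(\overline M1_{\Gamma_x},\varpi m_\ell)\lesssim\langle v\rangle^{1-\ell}\int_{\Gamma_x}\overline M(v')\langle v'\rangle^{\ell-1}\big(1+|v-v'|^{-1}\big)dv'.
$$
Hölder's inequality with exponents $5/3$ and $5/2$ bounds the integral by $C_\ell\theta$.

(c) As $|v|\to\infty$, the region $|v'|\le|v|^{1/2}$ contributes at most $(2c_\ell\int\overline M+o(1))\langle v\rangle^{1-\ell}$. The remaining region contributes an exponentially small amount. Both statements are uniform in $x$ and $O$. Since $c_\ell\to0$, the claim follows. $\square$

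## 4. Construction of the solutions

### The decomposition

We seek $F=M+b+r+g$ for all $t\in\mathbb R$. The beam $b$ and the kinetic remainder $r$ are defined on $\Omega$. The fluid part $g$ is defined on all of $\mathbb R^3$.

The unknown is $\mathbf u=(\varphi,r,g)$, where $\varphi$ is a function on $\mathbb R\times\Sigma_+$. It determines the beam by
$$
b=1_{\Gamma_x}(v)\exp\Big(-\int_0^{t_b}\nu[M+r+g](t-s,x-sv,v)\,ds\Big)\varphi(t-t_b,x_b,v).\tag{9}
$$
Thus $Db+\nu[M+r+g]b=0$, with $b=\varphi$ on $\Sigma_+$ and $b=0$ on $\Sigma_-$.

Put $h=b+r$ and $\chi=1_{|v|\le R}$, and define
$$
S=\mathcal Kb+(1-\chi)\mathcal Kr+Q^+(h,h+2g)-g\,\nu[h]-b\,\nu[b].
$$
Let $\zeta(t)$ be either $1$ or $1_{t>0}$. Extend $p$ and $r$ by zero inside $O$. Define a map $\mathbf u\mapsto\tilde{\mathbf u}$ by the successive formulas
$$
\begin{aligned}
\tilde r&=\mathcal T_{\nu[F]}S,\\
\tilde g&=1_{t>0}G^tp+\mathbf G\big(\chi\mathcal K\tilde r+Q(g,g)\big),\\
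\tilde\varphi&=\zeta\varphi_0+\mathcal R_d\tilde r+\mathcal R\tilde g-\tilde g .
\end{aligned}\tag{10}
$$

A fixed point solves the equation and boundary condition in (1) for $t>0$. Indeed, the equations for $b$, $r$ and $g$ add up to
$$
DF=(\mathcal K-\nu)g+Q(g,g)+\mathcal Kh+Q^+(h,h+2g)-g\nu[h]-h\nu[F]=Q(F,F).
$$
On $\Sigma_+$ we have $F=M+\varphi+\mathcal R_sr+g=\mathcal R(M+r+g)=\mathcal RF$.

### Norms and constants

Choose $C_0$ such that
$$M+|\varphi_0|+\overline M+\sqrt M\le C_0\overline M.$$
By Lemma 6, we can fix $k\ge8$, and then $R$, such that
$$
2C_0Q^+(\overline M,\varpi m_\ell)+M\nu[\varpi m_\ell]\le\frac{\nu_*}4\langle v\rangle m_\ell
\qquad\text{for }|v|>R,\ \ell\in\{k-1,k\}.\tag{11}
$$
Write $m=m_k$. For admissible $(W,\sigma)$ define
$$
\|\varphi\|_W=\sup\frac{|\varphi|}{W\overline M},\qquad
\|r\|_W=\sup\frac{|r|}{WE\varpi m},\qquad
\|g\|_W=\sup\frac{\langle x\rangle^\sigma|g|_{j+1}}W,
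$$
and let $\|\mathbf u\|_W$ be their sum. We omit the subscript when $W=1$ and $\sigma=1$.

The symbol $\Delta$ denotes the difference of quantities belonging to two triples, possibly with different $(\zeta,p)$.

By Lemma 6(a), $|\chi\mathcal Kr|_j\le C\|r\|_WWE$. Proposition 3 and (2) therefore give a constant $C_1\ge1$ such that
$$
\begin{aligned}
\|\tilde g\|+\|\tilde\varphi-\zeta\varphi_0\|&\le C_1\big(\|\tilde r\|+\|g\|^2+\|p\|\big),\\
\|\Delta\tilde g\|+\|\Delta\tilde\varphi\|&\le C_1\big(\|\Delta\tilde r\|+(\|g_1\|+\|g_2\|)\|\Delta g\|+\|\Delta p\|+\sup|\Delta\zeta|\big).
\end{aligned}\tag{12}
$$
Here the traces of $\tilde r$ and $\tilde g$ inherit their interior bounds along characteristics.

We use the equivalent norm
$$N(\mathbf u)=\|r\|+\frac{\|\varphi\|+\|g\|}{4C_1}$$
and the complete metric space
$$\mathcal B_\zeta=\{\mathbf u:N(\mathbf u-(\zeta\varphi_0,0,0))\le\rho\},$$
where $\rho$ is small and $\delta\le\rho$.

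**Lemma 7.** On $\mathcal B_\zeta$ the map (10) is well defined, and
$$\nu[F]\ge\nu_*\langle v\rangle,\qquad |F|\le C_0\overline M+\rho\varpi m.$$
For triples in these balls and every admissible $(W,\sigma)$,
$$
|b|\le CE\overline M1_{\Gamma_x},\qquad|\Delta b|\le C\|\Delta\mathbf u\|_WWE\overline M1_{\Gamma_x},\tag{13}
$$
$$
\|\tilde r\|\le\tfrac12\|r\|+C(\delta+\rho^2),\qquad\|\Delta\tilde r\|_W\le\tfrac12\|\Delta r\|_W+C\rho\|\Delta\mathbf u\|_W,\tag{14}
$$
$$
|\tilde r|\le CEm,\qquad|\Delta\tilde r|\le C\|\Delta\mathbf u\|_WWEm.\tag{15}
$$

*Proof.* By (3) and Lemma 6(a), $\nu[M+r+g]\ge\nu_*\langle v\rangle$ for small $\rho$. So the exponential in (9) lies in $[0,1]$, and the bound on $|F|$ follows.

For $s\in[0,1]$ we have $M+s\varphi_0=(1-s)M+s\mathcal RM\ge0$. Hence
$$M+b\ge M1_{\Gamma_x^c}-C\rho\overline M.$$
By convexity, $\Gamma_x^c$ contains a half-space through the origin. Thus (3) gives $\nu[F]\ge(2\nu_*-C\rho)\langle v\rangle\ge\nu_*\langle v\rangle$.

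The difference of two exponentials in (9) is at most
$$C\|\Delta\mathbf u\|_W\,W(t)\,\langle v\rangle t_b\,e^{\kappa t_b-\nu_*\langle v\rangle t_b}.$$
Together with $|v|t_b\ge|x|-L$, this gives (13).

Every term of $S$ contains $b$ or $r$, and hence a factor $E$. After expanding $h=b+r$, the terms are of three kinds:

* Each term containing $b$ has a factor $\theta$, by Lemma 6(b).
* The term $(1-\chi)\mathcal Kr$ is controlled by (11).
* The remaining terms, $Q^+(r,r+2g)-g\nu[r]$, are quadratic in $(r,g)$ and are controlled by Lemma 6(a).

The same classification applies to differences. Therefore
$$
\begin{aligned}
|S|&\le E\langle v\rangle m\Big(\frac{\nu_*}4\|r\|+C\theta+C\rho^2\Big),\\
|\Delta S|&\le WE\langle v\rangle m\Big(\frac{\nu_*}4\|\Delta r\|_W+C(\theta+\rho)\|\Delta\mathbf u\|_W\Big).
\end{aligned}
$$
Lemma 4 gives the first bound in (14). Since $\theta\le C$, it also gives the first bound in (15).

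Finally,
$$\Delta\tilde r=\mathcal T_{\nu[F_1]}\big(\Delta S-\tilde r_2\,\nu[\Delta F]\big),\qquad|\nu[\Delta F]|\le CW\langle v\rangle\|\Delta\mathbf u\|_W .$$
Apply Lemma 4 again. Using $|\tilde r_2|\le C\rho E\varpi m$ gives the second bound in (14). Using $|\tilde r_2|\le CEm$ gives the second bound in (15). $\square$

### The fixed point

By (12) and (14), for some $C_2\ge1$,
$$N(\tilde{\mathbf u}-(\zeta\varphi_0,0,0))\le\tfrac58\rho+C_2(\delta+\|p\|+\rho^2),$$
and
$$N(\Delta\tilde{\mathbf u})\le\big(\tfrac58+C\rho\big)N(\Delta\mathbf u)+\|\Delta p\|+\sup|\Delta\zeta|.\tag{16}$$
Take $\rho=8C_2(\delta+\|p\|)$, with $\delta_0$ small. For fixed $(\zeta,p)$, the map (10) is then a contraction of $\mathcal B_\zeta$. Its fixed point lies in every nonempty closed invariant subset.

Values of (10) at time $t$ depend only on the past. We therefore obtain three solutions.

* **$\zeta=1$, $p=0$.** The time-independent triples form an invariant set. The fixed point $\mathbf u_s$ gives a steady solution $F_s$.
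* **$\zeta=1$, general $p$.** The triples equal to $\mathbf u_s$ for $t<0$ form an invariant set. Along characteristics, $b$ and $r$ are continuous across $t=0$, while $g$ jumps by $p$. So $F(0+)=F_s+p$.
* **$\zeta=1_{t>0}$.** The triples vanishing for $t<0$ form an invariant set. So $F(0+)=M+p$.

By (13) and (15), each of these solutions satisfies $|F-M|\le Cm\langle x\rangle^{-1}$. In particular it satisfies the condition at infinity.

## 5. Proof of Theorem 2

### Convergence

Let $\Delta\mathbf u=\mathbf u-\mathbf u_s$. By (16), $\|\Delta\mathbf u\|\le C\mathcal E$.

Take $(W,\sigma)$ as in (6). The norm $\|\Delta\mathbf u\|_W$ is finite because $W$ is bounded below. By (14),
$$\|\Delta r\|_W\le C\rho\|\Delta\mathbf u\|_W .$$

Apply Proposition 3(b) with $H_1=\chi\mathcal K\Delta r$ and $H_2=Q(g,g)-Q(g_s,g_s)$. Since $|H_2|_j\le C\rho\langle x\rangle^{-1}|\Delta g|_{j+1}$, we may take $A_0=C\mathcal E$ and $A_1=C\rho\|\Delta\mathbf u\|_W$.

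The term $G^tp$ is handled by Proposition 3(c). The term $(1-\zeta)\varphi_0$ is supported where $W=1$. Altogether,
$$\|\Delta\mathbf u\|_W\le C_\gamma\mathcal E+C_\gamma\rho\|\Delta\mathbf u\|_W .$$
For small $\delta_0$ the last term is absorbed. Then (13) and (15) give $|F-F_s|\le C_\gamma\mathcal EWm$. Letting $t_0\to\infty$ proves the decay estimate.

### Uniqueness and positivity

**Lemma 8.** Let $F$ be one of the solutions constructed above. Let $f$ be absolutely continuous along characteristics on $[0,T]$, with $0\le f\le Am$ for some $A$. Suppose that $f(0)=0$, that $f\le\mathcal Rf$ on $\Sigma_+$, and that
$$Df+\nu[F]f\le H:=2Q^+(|F|,f)+Q^+(f,f)+Am\,\nu[f].$$
If $\delta_0$ is small, independently of $A$ and $T$, then $f=0$.

*Proof.* Put $\ell=k-1$ and $y=\sup_{t\le t_1}f/m_\ell$, and let $f_1=\mathcal T_{\nu[F]}(1_{t>0}H)$.

Backward rays from $\Sigma_-$ do not meet the body, so $f\le f_1$ on $\Sigma_-$. Integrating along characteristics then gives, for $t\le t_1$,
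$$f\le f_1+C\overline M\sup_{t\le t_1,\ x\in\partial O}\int_{u\cdot n<0}f_1|u|\,du.\tag{17}$$
Since $H\le C_A\langle v\rangle m=C_Am_\ell$, we first obtain $y\le C_At_1$.

For any $R'\ge\max(R,1)$, Lemmas 6 and 7 and (11) give
$$H\le y\,m_\ell\Big(\frac{\nu_*}4\langle v\rangle1_{|v|>R'}+C(\rho+y)\langle v\rangle+C_{A,R'}\Big).$$
Hence
$$f_1\le y\,m_\ell\Big(\tfrac141_{|v|>R'}+C(\rho+y)+C_{A,R'}t_1\Big).$$
Since $\int_{|u|>R'}|u|m_\ell\,du\le C/R'$, inequality (17) yields
$$y\le y\Big(\tfrac14+\frac C{R'}+C(\rho+y)+C_{A,R'}t_1\Big),$$
where $C$ is independent of $A$ and $R'$.

Assume $C\rho\le\frac14$. Choose $R'$ large and then $t_1$ small. The bracket is then less than one, so $y=0$. Repeat the argument on successive intervals of length $t_1$. $\square$

Let $F'$ be another solution with the same initial datum and with $|F'|\le Am$ on $[0,T]$. The difference $f'=F'-F$ satisfies
$$Df'+\nu[F]f'=2Q^+(F,f')+Q^+(f',f')-F'\nu[f'].$$
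Lemma 8 applies to $|f'|$, after enlarging $A$. So $F'=F$.

Now suppose $F_0\ge0$, and let $F_-=\max(-F,0)$. We have $Q^+(F,F)\ge-2Q^+(|F|,F_-)$, and $\mathcal R$ preserves positivity. Lemma 8 applies to $F_-$, so $F\ge0$. This proves Theorem 2. $\blacksquare$

## 6. Proof of Theorem 1

The solution $F_s$ was constructed in Section 4, with $\rho=8C_2\delta$. Apply Section 5 with $F_0=M$ and $\gamma=\frac12$. It shows that $F_s$ is a limit of nonnegative functions, so $F_s\ge0$.

**Decay.** Enlarge $C_1$ at the outset so that it also covers Proposition 3(a) with $Y=Z$. If $p=0$ and $|g|_{j+1}\le4C_1\rho Z\langle x\rangle^{-1}$, then
$$|\tilde g|_{j+1}\le C_1\big(\rho+(4C_1\rho)^2\big)Z\langle x\rangle^{-1}\le4C_1\rho Z\langle x\rangle^{-1}.$$
This bound defines a nonempty closed invariant subset of $\mathcal B_1$, so it holds for $g_s$. With (13) and (15) we obtain
$$|F_s-M|\le Cm\big(E+\delta Z\langle x\rangle^{-1}\big).\tag{18}$$
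Since $Z\le1$, assertion 1 follows.

**Free-molecular approximation.** We have $\|\varphi_s-\varphi_0\|+\|r_s\|+\|g_s\|\le C\delta$, and the damping in (9) is at most $C\langle v\rangle$. Therefore
$$|F_s-F_{\rm fm}|\le C\delta\varpi m+C\overline M\langle v\rangle\,t_b1_{\Gamma_x}.$$
After multiplication by $\langle v\rangle^3$, the first term has integral $O(\delta)$ by Lemma 6.

The second term vanishes on $\partial O$. In $\Omega$,
$$t_b\le\frac{|x|+\varepsilon}{|v|}\ \text{ in case (A)},\qquad t_b\le\frac{|x\times e|+\varepsilon}{|v\times e|}\ \text{ in case (B)}.$$
Use (7), with spherical coordinates in case (A) and cylindrical coordinates in case (B). The second term then contributes $O(\varepsilon)$, and $\varepsilon\le\delta$.

The force and the heat transfer are the components of
$$-\int_{\partial O}\int\big(v,\tfrac12|v|^2\big)(v\cdot n)F\,dv\,dS.$$
Assertion 2 follows.

**The Mach cone.** Let $|U|>c$ and $d=\operatorname{dist}(x,\mathcal C)>0$. The set $\mathcal C$ is a closed convex cone. Projecting $x$ onto it gives a unit vector $\omega$ with $\omega\cdot x=d$ and $\omega\cdot y\le0$ for all $y\in\mathcal C$. Taking $y=U+c\omega$ shows that $U\cdot\omega+c\le0$.

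Put $s=d/(2|x|)\le\frac12$ and $\omega'=\omega-sU/|U|$. Then
$$|\omega'|\le\tfrac32,\qquad\omega'\cdot x\ge\frac d2,\qquad U\cdot\omega'+c|\omega'|\le-s(|U|-c).$$
Hence $\eta=c_1s\,\omega'$ belongs to $\mathcal H$ when
$$c_1=\min\Big(\kappa,\frac{4(|U|-c)}{9D_0}\Big).$$
It follows that
$$Z(x)\le e^{-\eta\cdot x}\le\exp\Big(-\frac{c_1d^2}{4|x|}\Big).$$
Inserting this bound in (18) proves assertion 3. $\blacksquare$
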